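\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CH}{{\rm CH}}
\newcommand{\Alb}{{\rm Alb}}
\newcommand{\alb}{{\rm alb}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Div}{{\rm Div}}
\newcommand{\divf}{{\rm div}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ker}{{\rm Ker}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ov}{\overline}

\begin{document}

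\title{0-cycles on singular varieties over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 14C25; Secondary 19E15, 13C10}
\keywords{Algebraic cycles, singular varieties, Bloch--Beilinson conjecture, projective modules}
\maketitle

\begin{quote}\emph{Abstract.}
Let $k$ be the algebraic closure of $\F_p(t)$. We show that the Levine--Weibel Chow group of a reduced affine $k$-scheme of pure dimension at least two embeds in the Chow group of any smooth alteration, whatever the singularities. For projective varieties, the same holds rationally for the Albanese kernel. Hence the Bloch--Beilinson conjecture on 0-cycles for singular varieties over $k$ follows from its smooth case. We obtain unconditionally the vanishing of the Chow group of 0-cycles, and the splitting of projective modules of top rank, on every uniruled affine variety of dimension at least two over $k$.
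\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}

Over a large field, singularities can make the Chow group of 0-cycles enormous, even on a rational affine surface. The conjectures of Bloch and Beilinson predict that this does not happen over the algebraic closure of a global field. We prove this prediction in positive characteristic, in every dimension and with no condition on the singularities. In this section we state the results, compare them with earlier work and sketch the proofs.

Throughout, $k$ is an algebraic closure of $\F_p(t)$. A \emph{smooth alteration} of a reduced scheme $X$ of pure dimension $d$ is a projective, surjective morphism $\pi\colon Y\to X$, where $Y$ is smooth of pure dimension $d$ and each of its components dominates a component of $X$. Smooth alterations exist by \cite{dJ}. We call $\pi$ a \emph{resolution} if it is an isomorphism over $X_\reg$.

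\subsection{0-cycles on affine schemes}

The Levine--Weibel Chow group $\CH^{LW}_0(X)$ \cite{LW} of an affine variety carries the obstruction to splitting vector bundles of top rank \cite{Mu}, \cite{Kr}. Over an algebraically closed field, Gupta and Krishna \cite[Theorem~1.1]{GK} identified it with $H^d_{\rm nis}(X,\sK^M_{d,X})$. To compute this group, one has to control the kernel of the pull-back to a resolution $Y$. When $X$ is regular in codimension one, they showed in positive characteristic that $\CH^{LW}_0(X)$ is the Chow group of $Y$ with modulus along the reduced exceptional divisor. For earlier results of this kind, see \cite{KS} and \cite{Mo}.

Over $\ov{\Q}$, Krishna and Srinivas \cite{KS} proved the vanishing of the Chow group for two-dimensional normal graded domains. See \cite{Kr-cdh} for work in higher dimension, and \cite{Sr} for the conjectural picture. Our first result says that over $k$ the kernel always vanishes.

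\begin{thm}\label{thm:affine}
Let $X$ be a reduced affine scheme of pure dimension $d\ge2$ over $k$, and let $\pi\colon Y\to X$ be a smooth alteration. Then
\[
\pi^*\colon \CH^{LW}_0(X)\to\CH_0(Y)_\Q
\]
is injective. If $\pi$ is a resolution, then $\pi^*\colon\CH^{LW}_0(X)\to\CH_0(Y)$ is an isomorphism.
\end{thm}

\subsection{The Bloch--Beilinson conjecture for singular varieties}

For an integral projective variety $X$, Esnault, Srinivas and Viehweg \cite{ESV} constructed an Albanese map $\CH^{LW}_0(X)_{\deg 0}\to\Alb(X)(k)$. Let $T(X)$ be its kernel. The conjecture of Bloch and Beilinson asserts that $T(X)_\Q=0$ when $X$ is smooth (see \cite{Be}, and \cite{Br} for recent work over function fields). The same is expected of singular varieties. We show that the singular case is no stronger than the smooth one.

\begin{thm}\label{thm:proj}
Let $X$ be an integral projective variety of dimension $d\ge2$ over $k$, and let $\pi\colon Y\to X$ be a smooth alteration with $Y$ connected. Then
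\[
\pi^*\colon T(X)_\Q\to T(Y)_\Q
\]
is injective. It is bijective if $\pi$ is birational.

In particular, if $T(S)_\Q=0$ for all smooth projective surfaces $S$ over $k$, then $T(X)_\Q=0$ for all such $X$.
\end{thm}

\subsection{Projective modules and complete intersections}

Theorem~\ref{thm:affine} has the following unconditional consequences.

\begin{cor}\label{cor:modules}
Let $X=\Spec(A)$ and $\pi\colon Y\to X$ be as in Theorem~\ref{thm:affine}.
\begin{enumerate}
\item A projective $A$-module $P$ of rank $d$ has a free summand of rank one if and only if $c_d(\pi^*P)=0$ in $\CH_0(Y)_\Q$.
\item Suppose that every component of $X$ is uniruled. Then
\[
\CH^{LW}_0(X)=H^d_{\rm nis}(X,\sK^M_{d,X})=0 .
\]
Every projective $A$-module of rank $d$ has a free summand of rank one, and the ideal of every regular closed point of $X$ is generated by $d$ elements.
\end{enumerate}
\end{cor}

Part (2) applies to all unirational affine varieties and to the affine cone over any projective variety of positive dimension. Normality is not needed.

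\subsection{0-cycles with modulus}

The same theorem shows that a modulus has no effect on an affine variety.

\begin{cor}\label{cor:modulus}
Let $X$ be a smooth affine variety of dimension $d\ge2$ over $k$ and let $D\subset X$ be an effective Cartier divisor. Then $\CH_0(X|D)\to\CH_0(X)$ is an isomorphism.
\end{cor}

\subsection{Scope of the results}

The hypothesis on the transcendence degree is sharp. Let $k'$ be an algebraically closed field of transcendence degree at least two over $\F_p$. The surface $xyz(1-x-y-z)=0$ in $\A^3_{k'}$ is resolved by four affine planes. Its rational Chow group of 0-cycles is nevertheless $K_2(k')_\Q\ne0$ (see \cite{DW}, \cite{LW}).

We do not prove the Bloch--Beilinson conjecture for smooth surfaces. Nor do we prove the analogues of our theorems over $\ov\Q$, since our argument counts points over finite fields.

\subsection{Outline of proofs}

In characteristic $p$, the group $\CH^{LW}_0(X)_\Q$ is a quotient of the Suslin homology of a smooth open subset of $X$. We therefore compare the Suslin homology of a smooth variety with the Chow group of a smooth compactification. The difference is generated by units attached to points of the boundary.

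The main issue is to show that such a unit can be moved along a boundary component. This is the function field case of Bloch's conjecture \cite{Bl} that the kernel of $SK_1(C)\to K^\times$ is torsion for a curve $C$ over a global field $K$. The kernel has been studied modulo divisible subgroups in \cite{Bl}, \cite{KaS} and \cite{KY}. Kahn's results \cite{Ka} apply when the total space of $C$ has a finite-dimensional motive and satisfies the Tate conjecture. We need the statement for all curves, and as we know of no published proof, we give one in \S\ref{sec:tame}. It uses an $\ell^2$ estimate on a finite incidence structure, in the spirit of Garland's method \cite{Ga}, with the spectral gap supplied by the Lang--Weil bound.

In \S\ref{sec:Suslin}, we deduce that the difference between the two groups is exactly the toric part of Serre's generalized Albanese variety. In \S\ref{sec:proofs}, we show that this torus is killed by curves going to infinity when $X$ is affine, and that what survives of it is detected by $\Alb(X)$ when $X$ is projective. The corollaries are proved in \S\ref{sec:appl}.

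\subsection{Notations}

Schemes are separated and of finite type over a field. We write $\F$ for $\ov\F_p$, and $M_\Q$ for $M\otimes\Q$. The group of 0-cycles on $U$ is $\sZ_0(U)$, and the normalization of an integral curve $C$ is $C^N$. The group $K_0$ is that of perfect complexes.

\section{Review of 0-cycles and Suslin homology}\label{sec:review}

This section collects the known results that we use. All schemes here are over $k$.

\subsection{The Levine--Weibel Chow group}

Let $X$ be reduced and quasi-projective of pure dimension $d$. Let $U\subset X_\reg$ be a dense open subset, with complement $Z$. A \emph{Cartier curve} relative to $Z$ is a purely one-dimensional closed subscheme $C\subset X$ which meets $Z$ in a finite set and is defined by a regular sequence at each point of this set.

Let $\sR^{LW}(X,U)\subset\sZ_0(U)$ be generated by the cycles $\divf_C(f)$, where $C$ is a Cartier curve and $f$ is an invertible rational function on $C$ which is a unit along $C\cap Z$. For $U=X_\reg$, the quotient $\sZ_0(U)/\sR^{LW}(X,U)$ is $\CH^{LW}_0(X)$.

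\begin{thm}\label{thm:known}
With this notation, the following hold.
\begin{enumerate}
\item {\rm (Levine \cite{Le})} The map $\sZ_0(U)\to\CH^{LW}_0(X)$ is surjective, and the kernel of the cycle class map $\sZ_0(U)/\sR^{LW}(X,U)\to K_0(X)$ is killed by $(d-1)!$.
\item {\rm (Krishna \cite{Kr})} If $X$ is affine and $d\ge2$, then $\CH^{LW}_0(X)$ is torsion-free.
\item {\rm (Esnault--Srinivas--Viehweg \cite{ESV})} If $X$ is integral and projective, then the Albanese map is universal among regular homomorphisms from $\CH^{LW}_0(X)_{\deg 0}$ to smooth commutative algebraic groups.
\end{enumerate}
\end{thm}

In (3), a homomorphism $\phi$ is called regular if $x\mapsto\phi([x]-[x_0])$ is a morphism on a dense open subset of $X_\reg$. By (1), we have $\CH^{LW}_0(X)_\Q=(\sZ_0(U)/\sR^{LW}(X,U))_\Q$ for every $U$.

Let $\pi\colon Y\to X$ be a smooth alteration. Choose $U$ so that $V=\pi^{-1}(U)$ is finite and flat over $U$. For $C$ and $f$ as above, flat pull-back gives
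\begin{equation}\label{eqn:pull}
\pi^*\divf_C(f)=\sum_j m_j\,\nu_{j*}\divf(f\circ\pi\circ\nu_j)
\end{equation}
(see \cite[\S1.7]{Fu}). Here the $\nu_j\colon C_j\to Y$ are the normalizations of the closures of the components of $\pi^{-1}(C\cap U)$, and the multiplicities $m_j$ do not depend on $f$. This defines $\pi^*\colon\CH^{LW}_0(X)\to\CH_0(Y)_\Q$. The map is independent of $U$ and compatible with further alterations.

If $\pi$ is a resolution, we may take $U=X_\reg$. We then get a map $\CH^{LW}_0(X)\to\CH_0(Y)$. It is surjective, because a 0-cycle on a smooth variety can be moved into any dense open subset.

\subsection{Relations with reduced modulus}

Let $\sR(X,U)\subset\sZ_0(U)_\Q$ be spanned by the cycles $\nu_*\divf(f)$, where
\begin{itemize}
\item $\nu\colon C\to X$ is a finite morphism from a smooth connected curve whose image meets $U$;
\item $f\in k(C)^\times$ is regular with value $1$ at every point of $\nu^{-1}(X\setminus U)$.
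\end{itemize}

\begin{lem}\label{lem:relations}
The map $\sZ_0(U)_\Q\to\CH^{LW}_0(X)_\Q$ kills $\sR(X,U)$.
\end{lem}

\begin{proof}
Let $\nu$ and $f$ be as above, with $f$ non-constant. The morphism
\[
(\nu,f)\colon C\setminus f^{-1}(1)\to X\times(\P^1\setminus\{1\})\cong X\times\A^1
\]
is finite, and its image lies in $U\times\A^1$. The direct image of the structure sheaf is therefore a perfect complex on $X\times\A^1$. The difference of its restrictions over $0$ and $\infty$ is the class of $\nu_*\divf(f)$ in $K_0(X)$.

In characteristic $p$ we have $K_0(X)[1/p]\cong K_0(X\times\A^1)[1/p]$ by Weibel's theorem (see \cite[Theorem~9.6]{TT}). So this difference is torsion. Now apply Theorem~\ref{thm:known}(1).
\end{proof}

\subsection{Suslin homology}\label{sec:H}

Let $V$ be smooth, and let $M(V)$ be its motive in Voevodsky's category with rational coefficients \cite{Vo}. For $n\ge0$, put
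\[
h_n(V)=\Hom(\Q,M(V)(n)[n]).
\]
We use the following standard facts.

\smallskip
(H1) The group $h_0(V)$ is the rational Suslin homology in degree zero. If $V$ is dense and open in a projective scheme $Y$, then $h_0(V)=\sZ_0(V)_\Q/\sR(Y,V)$. In particular $h_0(Y)=\CH_0(Y)_\Q$ if $Y$ is smooth and projective.

(H2) We have $h_n(\Spec(k))=K^M_n(k)_\Q$. The group $h_n(V)$ is generated by the images of this group under the points $x\in V(k)$. Indeed, $M(V)(n)[n]$ is a direct summand of $M(V\times\mathbb G_m^n)$. For $n=1$, we write these generators as $(x,a)$ with $a\in k^\times$.

(H3) For a smooth projective curve $C$, duality identifies $h_1(C)$ with
\[
H^3(C,\Q(2))={\rm Coker}\Big(K_2(k(C))\to\bigoplus_{x\in C(k)}k^\times\Big)_\Q ,
\]
where the map is the tame symbol.

(H4) If $W\subset V$ is a smooth closed subscheme of pure codimension $c\ge1$, then the Gysin triangle gives an exact sequence
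\[
h_{n+c}(W')\longrightarrow h_n(V\setminus W)\longrightarrow h_n(V)\longrightarrow0,
\]
where $W'=W$ if $c=1$ and $W'=\emptyset$ if $c\ge2$. Indeed, the term on the left is $\Hom(\Q,M(W)(n+c)[n+2c-1])$, and Suslin homology vanishes in negative degrees. We denote the first map by $\partial$. It is natural for morphisms transversal to $W$ \cite{De}. If $V$ is a curve, $W$ is a point and $n=0$, then $\partial$ is, up to a universal sign, the usual map from $k^\times$ to the relative Picard group.

\subsection{The generalized Albanese variety}\label{sec:Alb}

Let $V$ be a dense open subset of a smooth connected projective variety $Y$. Let $B_i$, $i\in I$, be the components of $Y\setminus V$ of codimension one. Let $\Lambda\subset\Z^I$ be the group of divisors $\sum n_iB_i$ which are algebraically equivalent to zero.

Serre's Albanese variety $\Alb(V)$ is universal for morphisms from $V$ to semi-abelian varieties. It is an extension of $\Alb(Y)$ by the torus $G_V$ with character group $\Lambda$. This description is functorial, the map on character groups being the pull-back of divisors \cite{Se}, \cite{Ra}. The Albanese map $\alb$ on 0-cycles of degree zero factors through Suslin homology \cite{SS}.

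By a \emph{test curve} we mean a non-constant morphism $\nu\colon C\to Y$ from a smooth connected projective curve whose image meets $V$. Put $\Sigma=\nu^{-1}(Y\setminus V)$. For $y\in\Sigma$ and $a\in k^\times$, choose $f\in k(C)^\times$ with $f(y)=a$ and with value $1$ at the other points of $\Sigma$. The class
\[
[\nu,y,a]=\nu_*\divf(f)\in h_0(V)
\]
does not depend on the choice of $f$, and it dies in $\CH_0(Y)_\Q$. Let $\chi_{\nu,y}$ be the cocharacter $D\mapsto\ord_y(\nu^*D)$ of $G_V$. Functoriality for $C\setminus\Sigma\to V$ gives, with a suitable sign convention,
\begin{equation}\label{eqn:alb}
\alb(\nu_*\divf(f))=\chi_{\nu,y}(a)\in G_V(k).
\end{equation}

\section{Tame symbols on surfaces over $\ov\F_p$}\label{sec:tame}

Let $S$ be a smooth connected projective surface over $\F$. Consider the Gersten complex
\begin{equation}\label{eqn:Gersten}
K_2(\F(S))\xrightarrow{\ {\rm tame}\ }\bigoplus_{C\subset S}\F(C)^\times\xrightarrow{\ \divf\ }\sZ_0(S),
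\end{equation}
where $C$ runs through the integral curves on $S$. The goal of this section is the following statement.

\begin{prop}\label{prop:tame}
The complex \eqref{eqn:Gersten} is exact in the middle after tensoring with $\Q$.
\end{prop}

\subsection{Split pencils}

Fix a very ample line bundle $H$ on $S$ and an integer $n\ge5$. Put $L=H^{\otimes n}$, $e=(L\cdot L)$ and $N=\dim|L|$. The sections of $L$ separate all subschemes of $S$ of length at most six.

Choose a finite field over which $S$ and $H$ are defined, and let $\F_q$ run through its finite extensions. All implied constants below depend only on $S$ and $L$. A line $\ell\subset|L|$ defined over $\F_q$ is called \emph{split} if its base scheme $Z_\ell$ consists of $e$ distinct $\F_q$-points.

\begin{lem}\label{lem:split}
Let $A\in|L|(\F_q)$ be a smooth curve, and let $x\ne x'$ be points of $A(\F_q)$. The number of split lines $\ell$ with $A\in\ell$ and $x,x'\in Z_\ell$ is
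\[
\frac{q^{N-3}}{(e-2)!}\big(1+O(q^{-1/2})\big).
\]
\end{lem}

\begin{proof}
The curve $A$ is geometrically connected, being ample. The lines through $A$ correspond to the divisors cut out on $A$ by $|L|$. Those divisors which contain $x+x'$ form a projective space $P$ of dimension $N-3$.

Let $J\subset P\times A$ be the universal residual divisor. It is finite and flat of degree $e-2$ over $P$. The residual linear system separates subschemes of length two, so $J\to P$ is generically \'etale. We claim that its geometric monodromy group is the full symmetric group.

By the separation property, $J$ is a projective bundle over $A$. In particular, it is smooth. In the same way, the complement of the diagonal in $J\times_PJ$ is a projective bundle over the complement of the diagonal in $A\times A$. So the monodromy group is doubly transitive.

Fix a geometric point $y\in A\setminus\{x,x'\}$. The system residual to $x+x'+2y$ still separates subschemes of length two. Hence there is a geometric point $b\in P$ whose fiber in $J$ is $2y$ plus $e-4$ other distinct points. Over the strict henselization of $P$ at $b$, the scheme $J$ is the disjoint union of $e-4$ sections and a local scheme of degree two. The latter is regular and hence integral. So the monodromy group contains a transposition. The claim follows.

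Consider now the variety of points of $P$ together with an ordering of the residual divisor, which is required to consist of $e-2$ distinct points other than $x$ and $x'$. By the claim, it is geometrically irreducible of dimension $N-3$. As $(A,x,x')$ varies, these varieties are the fibers of a single morphism of finite type. The Lang--Weil estimate \cite{LaW} therefore applies uniformly and proves the lemma.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $h(A,x)$ be a real-valued function of a smooth curve $A\in|L|(\F)$ and a point $x\in A(\F)$. Suppose that
\[
\sum_{x\in A\cap A'}h(A,x)=\sum_{x\in A\cap A'}h(A',x)
\]
whenever $A$ and $A'$ are smooth and transversal. Then $h(A,x)$ depends only on $x$.
\end{lem}

\begin{proof}
It suffices to prove this for the restriction of $h$ to $\F_q$-rational pairs, for all large $q$. Subtracting a function of $x$ preserves the hypothesis. So we may assume that
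\begin{equation}\label{eqn:mean}
\sum_{A\ni x}h(A,x)=0\quad\text{for every }x\in S(\F_q),
\end{equation}
and we have to prove that $h=0$. We set $h(A,x)=0$ for singular $A$, and put $\|h\|^2=\sum h(A,x)^2$. We shall estimate in two ways the quantity
\[
Q=\sum_{\ell\ {\rm split}}\ \sum_{A\in\ell(\F_q)}\Big(\sum_{x\in Z_\ell}h(A,x)\Big)^2 .
\]

\textbf{Step 1: a lower bound.} Fix a smooth $A$, write $h_x=h(A,x)$, and put $\kappa=q^{N-3}/(e-2)!$. We have $|A(\F_q)|=q+O(q^{1/2})$. Summing Lemma~\ref{lem:split} over $x'$, we see that $x$ belongs to $Z_\ell$ for
\[
\frac{\kappa q}{e-1}\big(1+O(q^{-1/2})\big)
\]
split lines $\ell$ through $A$. Expanding the square, the contribution of $A$ to $Q$ is thus at least
\[
\frac{\kappa q}{e-1}\big(1-O(q^{-1/2})\big)\sum h_x^2
+\kappa\Big(\big(\sum h_x\big)^2-\sum h_x^2\Big)
-O(\kappa q^{-1/2})\big(\sum|h_x|\big)^2 .
\]
By the Cauchy--Schwarz inequality, the last term is $O(\kappa q^{1/2})\sum h_x^2$. Hence there is a constant $c_0>0$ such that, for large $q$,
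\begin{equation}\label{eqn:lower}
Q\ge c_0\,q^{N-2}\|h\|^2 .
\end{equation}

\textbf{Step 2: an upper bound.} The singular members of $|L|$ form a closed subset defined by equations of bounded degree. So for large $q$, a line with one smooth member has at least $q/2$ smooth $\F_q$-rational members. If the line $\ell$ is split, then by hypothesis $\sum_{x\in Z_\ell}h(A,x)$ takes the same value on all of these. The contribution of $\ell$ to $Q$ is therefore at most
\[
\frac2q\Big(\sum_{x\in Z_\ell}\ \sum_{A\in\ell(\F_q)}h(A,x)\Big)^2
\le\frac{2e}q\sum_{x\in Z_\ell}\Big(\sum_{A\in\ell(\F_q)}h(A,x)\Big)^2 .
\]

Fix $x$, and let $P_x\cong\P^{N-1}$ be the space of members of $|L|$ through $x$. Two distinct rational points of $P_x$ lie on exactly one line, and each rational point lies on $r=|\P^{N-2}(\F_q)|$ rational lines. Summing over \emph{all} rational lines of $P_x$ and using \eqref{eqn:mean}, we get
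\[
\sum_{\ell\subset P_x}\Big(\sum_{A\in\ell(\F_q)}h(A,x)\Big)^2=(r-1)\sum_{A\ni x}h(A,x)^2 .
\]
Since $r\le2q^{N-2}$, it follows that $Q\le4e\,q^{N-3}\|h\|^2$. Together with \eqref{eqn:lower}, this forces $h=0$ for large $q$.
\end{proof}

\subsection{Smooth curves with prescribed contact}

\begin{lem}\label{lem:contact}
Let $D=\bigcup C_i$ be a very ample reduced divisor on $S$ with simple normal crossings. Let $y,y_0$ be points of the same component $C_i$, with $y_0$ a smooth point of $D$. Then there is an integer $m>0$ with the following property. For all large $n$, there are smooth curves $A,A'\in|nD|$ such that the pull-back of $A'-A$ to $\coprod_jC_j$ is the divisor $m(y-y_0)$ on $C_i$.
\end{lem}

\begin{proof}
We define two Cartier divisors $\langle y\rangle$ and $Z$ on $D$. If $y$ is a smooth point of $D$, let $\langle y\rangle=y$ and $Z=0$. If $y$ is a node, let $v$ and $u$ be local equations of $C_i$ and of the other branch, respectively. Both divisors are then supported at the node. We define $\langle y\rangle$ by the rational function which is $u$ on $C_i$ and $1$ on the other branch, and we define $Z$ by $u+v$. Note that $Z+m\langle y\rangle$ is then effective, with local equation $u^{m+1}+v$.

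The divisor $\langle y\rangle-y_0$ has degree zero on every component of $D$. The group $\Pic^0(D)(\F)$ is torsion. So $m(\langle y\rangle-y_0)$ is the Cartier divisor of a rational function $g$ on $D$, for some $m>0$.

For large $n$, there is a section $s\in H^0(D,\sO_D(nD))$ with divisor $Z+my_0+R$, where $R$ is effective and misses the nodes. Then $gs$ is a regular section with divisor $Z+m\langle y\rangle+R$. For large $n$, both sections lift to $S$. It remains to check that general lifts define smooth curves.

A lift can be changed by $\sigma t$, where $\sigma$ is the equation of $D$ and $t\in H^0(S,\sO((n-1)D))$. Since $(n-1)D$ is very ample, being singular at a given point of $S\setminus D$ imposes three conditions on $t$. So a general lift is smooth away from $D$. At each of its finitely many zeros on the smooth locus of $D$, a general lift has non-zero derivative in a direction transversal to $D$. If it vanishes at a node, then it is a unit times $u+v$ or $u^{m+1}+v$ modulo $uv$. So it is smooth there too.
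\end{proof}

\subsection{Proof of Proposition~\ref{prop:tame}}

Let $z=\sum_i(C_i,f_i)$ be a cycle in the middle term of \eqref{eqn:Gersten}.

\textbf{Step 1: normal crossings.} Choose a sequence of point blow-ups $\rho\colon S'\to S$ such that $\rho^{-1}(\bigcup C_i)$ has simple normal crossings and contains all exceptional curves. Regard the $f_i$ as functions on the strict transforms. The sum of their divisors lies on the exceptional fibers and has degree zero on each. These fibers are connected unions of projective lines. So we obtain a cycle $z'$ on $S'$ by adding functions on exceptional curves.

Proper push-forward is a map of Gersten complexes \cite[Proposition~4.6]{Ro}, and $\rho_*z'=z$. We may thus replace $z$ by $z'$. After adding a general smooth curve of large degree carrying the function $1$, we may assume that $D=\bigcup C_i$ is very ample with simple normal crossings.

Choose a point $y_i\in C_i$ in the smooth locus of $D$, for each $i$. Fix $n\ge5$ so large that Lemma~\ref{lem:contact} applies to all pairs $(y,y_i)$ with $y$ in the support of $\divf(f_i)$. Put $L=\sO(nD)$ and $e=(L\cdot L)$.

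\textbf{Step 2: passing to functionals.} As $\F^\times$ is torsion, the divisor map embeds $\bigoplus_C\F(C)^\times_\Q$ in $\bigoplus_C\Div(C^N)_\Q$. It therefore suffices to prove that $c(z)=0$ for every linear form
\[
c\colon\bigoplus_C\Div(C^N)_\Q\to\Q
\]
which kills the divisors of all tame symbols. We view $c$ as a function $c(C,y)$ of a curve $C$ and a point $y\in C^N(\F)$.

For distinct integral curves $C$ and $C'$, put
\[
\langle C,C'\rangle=\sum_{y\in C^N(\F)}\ord_y(C'|_{C^N})\,c(C,y),
\qquad
\omega(C,C')=\langle C,C'\rangle-\langle C',C\rangle .
\]
Set $\omega(C,C)=0$, and extend $\omega$ to an alternating bilinear form on $\Div(S)$. The tame symbol of $\{f,g\}$ along $C$ is the restriction of $\pm f^{\ord_Cg}g^{-\ord_Cf}$. Hence the value of $c$ on the tame symbol of $\{f,g\}$ is $\omega(\divf(g),\divf(f))$. So $\omega$ vanishes on pairs of principal divisors.

For $A\in|L|$, put $u(A)=\omega(A,nD)$. The equation $\omega(A-nD,A'-nD)=0$ reads
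\[
\omega(A,A')=u(A)-u(A').
\]
For smooth transversal $A$ and $A'$, this says that $h(A,x)=c(A,x)-u(A)/e$ satisfies the hypothesis of Lemma~\ref{lem:rigid}. Hence $h(A,x)=b(x)$ for a function $b\colon S(\F)\to\Q$.

Subtract from each $c(C,y)$ the value of $b$ at the image of $y$. This does not change $c(z)$, since $z$ is a cycle. It does not change $\omega$, since local intersection numbers are symmetric. We may therefore assume that
\begin{equation}\label{eqn:const}
c(A,x)=u(A)/e\quad\text{for all smooth }A\in|L|\text{ and all }x\in A(\F).
\end{equation}

\textbf{Step 3: conclusion.} Let $A\in|L|$ be smooth. As $(A\cdot D)=e/n$, equation \eqref{eqn:const} gives $\langle A,D\rangle=u(A)/n$. By definition, $u(A)=n\langle A,D\rangle-n\langle D,A\rangle$. It follows that $\langle D,A\rangle=0$.

Applying this to the two curves of Lemma~\ref{lem:contact}, we get $c(C_i,y)=c(C_i,y_i)$ for every $y$ in the support of $\divf(f_i)$. Thus
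\[
c(z)=\sum_i\deg(\divf(f_i))\,c(C_i,y_i)=0 .
\]
This completes the proof. \qed

\section{Suslin homology over $k$}\label{sec:Suslin}

We return to the field $k$, and show that units on a smooth connected variety can be moved freely.

\begin{prop}\label{prop:h1}
Let $V$ be a smooth connected quasi-projective variety over $k$. Then the map $h_1(V)\to k^\times_\Q$ is an isomorphism.
\end{prop}

\begin{proof}
By (H2), we have to show that $(x,a)=(y,a)$ for all $x,y\in V(k)$ and $a\in k^\times$. Any two points lie in the image of a smooth connected curve. So we may assume that $V$ is a curve. Let $C$ be its smooth completion. The group $K_2$ of a global function field is torsion \cite{BT}, so $K_2(k)_\Q=0$. By (H4), we get $h_1(V)\cong h_1(C)$.

The data $C,x,y,a$ are defined over the function field $K$ of a smooth projective curve $B$ over $\F$. By resolution of surfaces, $C_K$ is the generic fiber of a morphism $S\to B$ with connected fibers, where $S$ is a smooth projective surface. The points $x$ and $y$ extend to sections $\ov x$ and $\ov y$. In \eqref{eqn:Gersten}, the element $(\ov x,a)-(\ov y,a)$ has divisor
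\[
\sum_{b\in B(\F)}\ord_b(a)\big([\ov x(b)]-[\ov y(b)]\big).
\]
The fibers are connected, and the $\F$-points of a Jacobian are torsion. So a multiple of each summand is a sum of divisors of functions on components of the fiber over $b$.

A positive multiple of $(\ov x,a)-(\ov y,a)$ can therefore be completed to a cycle by adding terms on vertical curves. By Proposition~\ref{prop:tame}, a multiple of this cycle is a tame symbol. Its horizontal part is then a tame symbol on $C_K$. We extend scalars to $k$ and conclude by (H3).
\end{proof}

The next result is the key step in the proofs of the main theorems. We use the notation of \S\ref{sec:Alb}.

\begin{thm}\label{thm:torus}
Let $V$ be a dense open subset of a smooth connected projective variety $Y$ of dimension $d\ge2$ over $k$. Put
\[
N_V=\Ker\big(h_0(V)\to\CH_0(Y)_\Q\big).
\]
Then the Albanese map induces an isomorphism $N_V\xrightarrow{\ \cong\ }G_V(k)_\Q$.
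\end{thm}

\begin{proof}
Choose a closed subset $W\subset Y\setminus V$ of codimension at least two in $Y$, such that the complement of $V$ in $Y\setminus W$ is the disjoint union of the smooth divisors $B_i\setminus W$. Stratifying $W$ by smooth subvarieties, we get $h_0(Y\setminus W)\cong h_0(Y)$ from (H4). Applying (H4) again, together with Proposition~\ref{prop:h1}, we obtain a surjection
\[
\tau\colon\Q^I\otimes k^\times\cong\bigoplus_{i\in I}h_1(B_i\setminus W)\longrightarrow N_V .
\]

Let $\epsilon_i$ be the standard basis of $\Q^I$. Let $\nu\colon C\hookrightarrow Y$ be a general complete intersection of $d-1$ very ample divisors. This curve is smooth and connected, misses $W$, and meets every $B_i$ transversally in a non-empty set. By the naturality in (H4), and after fixing the sign of $\tau$, we have
\begin{equation}\label{eqn:tau}
\tau(\epsilon_i\otimes a)=[\nu,y,a]\quad\text{for every }y\in C\cap B_i .
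\end{equation}

We regard $\Q^I$ as the dual of the space of divisors supported on $\bigcup B_i$. By \eqref{eqn:alb} and \eqref{eqn:tau}, the composite
\[
\alb\circ\tau\colon\Q^I\otimes k^\times\to G_V(k)_\Q=\Hom(\Lambda,\Q)\otimes k^\times
\]
is induced by restriction to $\Lambda$. It is surjective, with kernel $\Lambda^\perp\otimes k^\times$. It remains to show that $\tau$ kills this kernel.

Numerical and algebraic equivalence of divisors agree rationally. Fix a very ample class $H$ on $Y$. By the Hodge index theorem, a divisor $D$ is numerically trivial if and only if $(D\cdot H'\cdot H^{d-2})=0$ for all very ample $H'$. Hence $\Lambda^\perp$ is spanned by the vectors $\sum_i(C\cdot B_i)\epsilon_i$, with $C$ as above. For such a vector, \eqref{eqn:tau} gives
\[
\tau\Big(\sum_i(C\cdot B_i)\,\epsilon_i\otimes a\Big)=\sum_{y\in C\setminus V}[\nu,y,a].
\]
The right-hand side is the class of the divisor of any function on $C$ which takes the value $a$ at every point of $C\setminus V$. Taking the constant function $a$, we see that it is zero.
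\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:affine}}

By Theorem~\ref{thm:known}(2), it suffices to prove that $\pi^*$ is injective on $\CH^{LW}_0(X)_\Q$. The assertion about resolutions then follows, since the integral pull-back is surjective.

We are free to replace $\pi$ by a finer alteration. Let $\ov X$ be a projective closure of $X$. By \cite{dJ}, we may assume that $\pi$ is the restriction of a smooth alteration $\pi\colon\ov Y\to\ov X$. Put $E=\ov Y\setminus Y$. Choose a dense open subset $U\subset X_\reg$ such that $V=\pi^{-1}(U)$ is finite and flat over $U$.

\begin{lem}\label{lem:infinity}
The kernel of $\sZ_0(V)_\Q\to\CH_0(Y)_\Q$ is $\sR(Y,V)$.
\end{lem}

\begin{proof}
We may treat one component of $\ov Y$ at a time. It is clear that $\sR(Y,V)$ lies in the kernel and contains $\sR(\ov Y,V)$. Let $w$ be an element of the kernel.

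\textbf{Step 1.} The class of $w$ in $\CH_0(\ov Y)_\Q$ is a combination of points of $E$. For a point $x\in E$, choose a test curve $\nu\colon C\to\ov Y$ and a point $y\in C$ over $x$. Choose a function $f$ with a simple pole at $y$ and with value $1$ at the other points of $\nu^{-1}(\ov Y\setminus V)$. The part of $\nu_*\divf(f)$ lying in $Y$ belongs to $\sR(Y,V)$, and its class in $\CH_0(\ov Y)$ is $[x]$. After subtracting such cycles, we may assume that the class of $w$ in $h_0(V)$ lies in $N_V$.

\textbf{Step 2.} If $\nu$ is a test curve and $\nu(y)\in E$, then $[\nu,y,a]$ is represented by an element of $\sR(Y,V)$. By Theorem~\ref{thm:torus} and \eqref{eqn:alb}, it is enough to show that the cocharacters $\chi_{\nu,y}$ with $\nu(y)\in E$ span $\Hom(\Lambda,\Q)$. So let $D\in\Lambda$ be killed by all of them. We have to show that $D=0$.

Suppose that the support of $D$ contains a point $x\in E$. Replacing $D$ by $-D$ if necessary, we may assume that $x$ lies on a component with positive coefficient. Let $g$ be a local equation of $D$ at $x$. The closure of the graph of $g$ in $\ov Y\times\P^1$ contains $(x,0)$. Choose an integral curve in this closure which passes through $(x,0)$ and meets the preimage of $V$. Its normalization is a test curve with a point $y$ over $x$ such that $\ord_y(\nu^*D)>0$. This is a contradiction.

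The components of $D$ are therefore complete subvarieties of $Y$. As $X$ is affine, $\pi$ maps them to points. Let $S\subset\ov Y$ be a general smooth complete intersection surface, with $S=\ov Y$ if $d=2$. The components of $D|_S$ are contracted by the generically finite morphism $S\to\ov X$. So their intersection matrix is negative definite. Since $D$ is numerically trivial, we get $D|_S=0$. As $S$ is general, $D=0$.
\end{proof}

Now let $z\in\sZ_0(U)_\Q$ be such that $\pi^*z=0$ in $\CH_0(Y)_\Q$. Write $z=\sum z_j$ according to the components $U_j$ of $U$. The cycles $\pi^*z_j$ lie on disjoint unions of components of $Y$, so each of them vanishes in $\CH_0(Y)_\Q$. By Lemma~\ref{lem:infinity}, we have $\pi^*z_j\in\sR(Y,V)$.

The morphism $\pi$ is proper and contracts no curve which meets $V$. Hence $\pi_*\sR(Y,V)\subset\sR(X,U)$. Since $\pi_*\pi^*z_j$ is a positive multiple of $z_j$, we conclude that $z\in\sR(X,U)$. By Lemma~\ref{lem:relations}, the cycle $z$ vanishes in $\CH^{LW}_0(X)_\Q$. \qed

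\subsection{Proof of Theorem~\ref{thm:proj}}

Choose $U\subset X_\reg$ such that $V=\pi^{-1}(U)$ is finite and flat over $U$. Put $Z=X\setminus U$.

\textbf{Step 1: the image of the relations.} Let $C$ be a Cartier curve relative to $Z$, and let $f$ be a unit along $C\cap Z$. With the notation of \eqref{eqn:pull}, define for each $x\in C\cap Z$ the cocharacter
\[
\chi_{C,x}=\sum_jm_j\sum_{y\in C_j,\ \pi\nu_j(y)=x}\chi_{\nu_j,y}
\]
of $G_V$. By \eqref{eqn:pull} and \eqref{eqn:alb}, the class of $\pi^*\divf_C(f)$ lies in $N_V$, and
\[
\alb(\pi^*\divf_C(f))=\prod_{x\in C\cap Z}\chi_{C,x}(f(x)).
\]
The values $f(x)\in k^\times$ can be prescribed independently. So the image of $\pi^*\sR^{LW}(X,U)$ in $\Alb(V)(k)$ is exactly $G'(k)$, where $G'\subset G_V$ is the subtorus generated by all the $\chi_{C,x}$.

By Theorem~\ref{thm:known}(1), the rule $z\mapsto(d-1)!\,\alb(\pi^*z)$ therefore defines a homomorphism
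\[
\phi\colon\CH^{LW}_0(X)_{\deg0}\to(\Alb(V)/G')(k).
\]
It is regular, because the fibers of $V\to U$ define a morphism from $U$ to a symmetric power of $V$. By Theorem~\ref{thm:known}(3), it kills $T(X)$. In particular, $\pi^*$ maps $T(X)_\Q$ into $T(Y)_\Q$.

\textbf{Step 2: injectivity.} Let $z\in\sZ_0(U)_\Q$ represent an element of $T(X)_\Q$ with $\pi^*z=0$ in $\CH_0(Y)_\Q$. The class of $\pi^*z$ lies in $N_V$. As $\phi(z)=0$, its Albanese image lies in $G'(k)_\Q$. By Step 1 and Theorem~\ref{thm:torus}, there is $r\in\sR^{LW}(X,U)_\Q$ such that $\pi^*(z-r)=0$ in $h_0(V)$.

Thus $\pi^*(z-r)\in\sR(Y,V)$. Pushing forward gives $z-r\in\sR(X,U)$. By Lemma~\ref{lem:relations}, we have $z=0$ in $\CH^{LW}_0(X)_\Q$.

\textbf{Step 3: surjectivity.} Suppose that $\pi$ is birational, so that $V=U$. Represent a given element of $T(Y)_\Q$ by $w\in\sZ_0(U)_\Q$. Its image in $\Alb(U)(k)_\Q$ lies in $G_U(k)_\Q$. By Theorem~\ref{thm:torus}, we may modify $w$ so that this image vanishes, without changing its class on $Y$.

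The group $\Alb(X)$ is an extension of a semi-abelian variety by a unipotent group, and the latter is killed by a power of $p$. The morphism from $U$ to the semi-abelian quotient factors through $\Alb(U)$. So the class of $w$ in $\CH^{LW}_0(X)_\Q$ lies in $T(X)_\Q$. It maps to the given element.

\textbf{Step 4: reduction to surfaces.} By Bertini's theorem, any 0-cycle on $Y$ lies on a smooth surface $S\subset Y$ obtained by taking successive smooth ample hypersurface sections. The map $\Alb(S)\to\Alb(Y)$ is an isogeny by the weak Lefschetz theorem. So $T(Y)_\Q$ is generated by the images of the groups $T(S)_\Q$. The last assertion of the theorem now follows from Step 2. \qed

\section{Applications}\label{sec:appl}

\subsection{Proof of Corollary~\ref{cor:modules}}

We use the following results of Murthy \cite{Mu} and Krishna \cite{Kr}, for a reduced affine algebra $A$ of dimension $d\ge2$ over an algebraically closed field.
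\begin{itemize}
\item A projective module $P$ of rank $d$ has a free summand of rank one if and only if $\sum_i(-1)^i[\wedge^iP^\vee]=0$ in $K_0(A)$.
\item If the classes of all regular closed points vanish in $K_0(A)$, then all these points are complete intersections.
\end{itemize}

(1) Let $U\subset X_\reg$ be a dense open subset over which $\pi$ is finite and flat. A general section of $P$ has a finite zero scheme contained in $U$. Let $z$ be the associated cycle. By the Koszul resolution, the class of $z$ in $K_0(A)$ is $\sum_i(-1)^i[\wedge^iP^\vee]$. The cycle $\pi^*z$ represents $c_d(\pi^*P)$. If this Chern class vanishes rationally, then $z=0$ in $\CH^{LW}_0(X)$ by Theorem~\ref{thm:affine}, and $P$ splits. The converse is clear.

(2) By Theorem~\ref{thm:affine}, the results just recalled and \cite[Theorem~1.1]{GK}, it is enough to construct one smooth alteration for which $\pi^*=0$. We can do this for one component of $X$ at a time. So assume that $X$ is integral.

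There is a dominant rational map $W\times\P^1\dashrightarrow X$, with $W$ projective of dimension $d-1$. Let $X'$ be the normalization of the closure of its graph in $W\times\P^1\times X$. Then $X'\to X$ is projective and generically finite. Choose a smooth alteration $Y\to X'$.

The generic fiber of $X'\to W$ is an open subscheme of $\P^1_{k(W)}$. It is not the whole line, because $X$ is affine and $X'\to X$ is dominant. We can therefore find a dense open subset $W^\circ\subset W$ with the following two properties.
\begin{itemize}
\item Over $W^\circ$, the scheme $X'$ is open in $W^\circ\times\P^1$ and has no complete fiber.
\item Over $W^\circ$, the morphism $Y\to X'$ is finite and flat.
\end{itemize}
A closed point of $X'$ over $W^\circ$ is a principal divisor on its fiber, which is a closed curve in $X'$. So its pull-back to $Y$ is rationally trivial. For $x$ in a dense open subset of $X$, the cycle $\pi^*[x]$ is a sum of such pull-backs. These points generate $\CH^{LW}_0(X)$ by Theorem~\ref{thm:known}(1). Hence $\pi^*=0$. \qed

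\subsection{Proof of Corollary~\ref{cor:modulus}}

Let $S_X=X\amalg_DX$ be the double of $X$ along $D$. It is a reduced affine scheme, and $X\amalg X\to S_X$ is a resolution. Binda and Krishna \cite{BK} constructed a split exact sequence
\[
0\to\CH_0(X|D)\xrightarrow{p_{+*}}\CH^{LW}_0(S_X)\xrightarrow{\iota_-^*}\CH_0(X)\to0 .
\]
Here $p_{+*}$ places a cycle on the first copy of $X$, and $\iota_\pm^*$ are the restrictions to the two copies. They state the sequence for their modified Chow group, which agrees with the Levine--Weibel group for affine schemes over an algebraically closed field \cite[Theorem~3.17]{BK}.

By Theorem~\ref{thm:affine}, the map $(\iota_+^*,\iota_-^*)\colon\CH^{LW}_0(S_X)\to\CH_0(X)\oplus\CH_0(X)$ is an isomorphism. So $\iota_+^*$ maps $\Ker(\iota_-^*)$ isomorphically onto $\CH_0(X)$. The composite $\iota_+^*\circ p_{+*}$ is the map of the corollary. \qed

\end{document}
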